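\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand{\bk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Gm}{{\mathbb{G}_{\mathrm m}}}
\newcommand{\Gr}{{\mathcal{G}r}}
\newcommand{\Gv}{{G^\vee}}
\newcommand{\Bv}{{B^\vee}}
\newcommand{\Tv}{{T^\vee}}
\newcommand{\Uv}{{U^\vee}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\tcN}{{\tilde{\mathcal{N}}}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\Kb}{\mathrm{K}^{\mathrm b}}
\newcommand{\DmixI}{\mathrm{D}^{\mathrm{mix}}_{(I)}}
\newcommand{\Parity}{\mathrm{Parity}}
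\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\simto}{\overset{\sim}{\longrightarrow}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\uExt}{\underline{\mathrm{Ext}}}
\newcommand{\uRHom}{R\underline{\mathrm{Hom}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[The affine Grassmannian and oriented cohomology]{The affine Grassmannian and the Springer resolution for oriented cohomology theories}
\author{Claude}
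\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Achar and Rider identified mixed Iwahori-constructible sheaves on the affine Grassmannian, over a field of good characteristic, with coherent sheaves on the dual Springer resolution. We extend this equivalence from ordinary cohomology to every oriented cohomology theory, for every reductive group and with no prime excluded. The coherent side is a smooth deformation of the Springer stack over the Lazard ring. In simply-laced type, and in general away from the lacing number, it is the Springer resolution attached to the formal group law.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

Let $\Gr$ be the affine Grassmannian of a connected complex reductive group $G$, and let $I$ be an Iwahori subgroup. Let $\Gv$ be the split dual group over $\Z$, with Borel subgroup $\Bv=\Tv\Uv$, and put $\tcN=T^*(\Gv/\Bv)$. Following the work of Arkhipov--Bezrukavnikov--Ginzburg \cite{abg} in characteristic zero, Achar--Rider \cite{ar} and Mautner--Riche \cite{mr2} constructed an equivalence
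\begin{equation}\label{eqn:ar}
\DmixI(\Gr,\bk)\simto\Db\Coh^{\Gv\times\Gm}(\tcN_\bk)
\end{equation}
for an algebraically closed field $\bk$ of good characteristic, under standard hypotheses on $\Gv$.

The left-hand side is the bounded homotopy category of parity complexes \cite{arc,jmw}. These are the summands of direct images from Bott--Samelson varieties, and morphisms between such direct images are given by the Borel--Moore homology of fiber products. That homology can be formed in any complex oriented theory. Let $\LL=\MU^*(\mathrm{pt})$ be the Lazard ring. An evenly graded commutative $\LL$-algebra $\bk$ is the same thing as a graded ring with a homogeneous formal group law $F$, and to each such $\bk$ we attach a category $\DmixI(\Gr,\bk)$ in \S\ref{ss:parity}. The additive law over a field gives the category in \eqref{eqn:ar}. Other laws give its analogues for $K$-theory, Morava $K$-theories, and complex cobordism.

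There is also a Springer resolution attached to $F$. Let $U^\vee_F$ be the scheme of families $(x_V)$ of nilpotent endomorphisms of the representations $V$ of $\Uv$ that are natural in $V$ and satisfy
\begin{equation}\label{eqn:Fder}
x_{V\otimes V'}=F(x_V\otimes1,\,1\otimes x_{V'}).
\end{equation}
It is an affine space (\S\ref{ss:UF}), and we put $\tcN_F=\Gv\times^{\Bv}U^\vee_F$. The additive law gives $U_F^\vee=\Lie\Uv$. For $F=x+y+\beta xy$ with $\beta$ invertible we get $U^\vee_F=\Uv$, so that $\tcN_F$ resolves the unipotent variety.

Let $\ell$ be the product of those $p\in\{2,3\}$ for which the Dynkin diagram of $G$ has an edge of multiplicity $p$. Thus $\ell=1$ in simply-laced type.

\begin{thm}\label{thm:main}
Let $G$ be any connected reductive group. There is a smooth algebraic stack $\fN$ over $\LL$, with a $\Gm$-action, such that for every evenly graded commutative $\LL$-algebra $\bk$ there is an equivalence of triangulated categories
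\[
P:\DmixI(\Gr,\bk)\simto\Db\Vect^{\Gm}(\fN_\bk)
\]
satisfying $P(\cF\{1\})\cong P(\cF)\la1\ra$. Moreover:
\begin{enumerate}
\item If $F$ is the additive law, then $\fN_\bk\cong[\tcN_\bk/\Gv]$.
\item If $\ell$ is invertible in $\bk$, then $\fN_\bk\cong[\tcN_F/\Gv]$.
\item The functor $P$ takes parity complexes to vector bundles. For a spherical parity complex $\cE$ there is a natural isomorphism $P(\cF\star\cE)\cong P(\cF)\otimes P(\cE)$.
\end{enumerate}
\end{thm}

Here $\Vect$ is the exact category of vector bundles. When $\bk$ is regular noetherian of finite dimension, the target is $\Db\Coh^{\Gm}(\fN_\bk)$. Part (3) is the form taken by the compatibility of \eqref{eqn:ar} with the geometric Satake equivalence; see Remark \ref{rmk:satake}. At good primes the formal group law drops out.

\begin{cor}\label{cor:good}
If the bad primes of $G$ are invertible in $\bk$, then for every formal group law there is an equivalence $\DmixI(\Gr,\bk)\cong\Db\Vect^{\Gv\times\Gm}(\tcN_\bk)$.
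\end{cor}

The stack $\fN$ is an explicit quotient of an affine space by a solvable group. At the primes dividing $\ell$ our presentation uses a group larger than $\Bv$. Proposition \ref{prop:sharp} shows that there the presentation by $\Bv$ does not deform with $F$, at least for the stack governing $I$-equivariant sheaves. All our results concern mixed categories; we do not describe the full category of constructible sheaves of $\MU$-modules.

\subsection{Comparison with the work of Achar--Rider and Mautner--Riche}

The functor of \cite{ar} is built from the perverse sheaf attached to the regular representation of $\Gv$, and we have no such object for a general $F$. The proof in \cite{mr2} uses a Kostant section together with a braid group action on coherent sheaves, following Dodd \cite{dodd}. We keep the Kostant section, but we never construct reflection functors on the coherent side.

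Instead, we define an exact tensor category $\sP$ of lattices over the equivariant cohomology ring of a point. Equivariant cohomology identifies the $I$-equivariant mixed category with $\Db(\sP)$. Restriction to the Kostant section identifies vector bundles with $\sP$ itself, whenever a presentation by $\Bv$ is available. In the remaining cases we recover a stack from $\sP$, and prove it smooth by deforming from the additive law.

The lattices with Bruhat flags, and the projectivity argument of \S\ref{ss:reflection}, are adapted from Fiebig \cite{fiebig} and Abe \cite{abe}. The proof of Proposition \ref{prop:ff} follows Ginzburg \cite{ginzburg}. The rank-one conditions in Definition \ref{defn:lattice} reflect the descriptions of the equivariant homology of $\Gr$ in \cite{bfm,yz}.

\subsection{Relationship to other work}

The expectation that a change of cohomology theory should replace the dual Lie algebra by its multiplicative, elliptic or formal-group analogue is due to Devalapurkar \cite{dev}. He proved statements of this kind over the regular locus in simply-laced type, and the idea of using the schemes $U^\vee_F$ here comes from his work. A $K$-theoretic Satake equivalence was conjectured earlier by Cautis--Kamnitzer \cite{ck}, who treated $\mathrm{SL}_n$.

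For ordinary cohomology, the non-mixed affine Hecke category was described by Bezrukavnikov--Riche \cite{br} in characteristic above explicit bounds, and by Dhillon--Taylor \cite{dt1,dt2} over $\Z$. The latter also argue by reduction to semisimple rank one. In view of the Koszul duality of Eberhardt--Eteve \cite{ee}, their results are closely related to the simply-laced $K$-theory case of Theorem \ref{thm:main}. We do not use the results of these papers.

\subsection{Contents of the paper}

Section \ref{sect:notation} fixes notation, and Section \ref{sect:lattices} studies lattices. Sections \ref{sect:parity} and \ref{sect:bundles} relate lattices to parity complexes and to vector bundles. Section \ref{sect:fgl} treats $\tcN_F$, and Section \ref{sect:general} constructs the stack in general. Theorem \ref{thm:main} and Corollary \ref{cor:good} are proved in Section \ref{sect:main}.

\section{Notation and preliminaries}\label{sect:notation}

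\subsection{Reductive groups}

Until Section \ref{sect:main}, \emph{$G$ is of adjoint type}. Let $T\subset G$ be a maximal torus and put $\bX=X_*(T)=X^*(\Tv)$. Letters $\alpha,\gamma$ denote roots of $G$, so the coroots $\alpha^\vee\in\bX$ are the roots of $\Gv$. The group $I$ corresponds to the positive roots, and $\Bv$ to the negative coroots. An \emph{$\alpha$-string} is a coset of $\Z\alpha^\vee$ in $\bX$. Let $W_{\mathrm{aff}}$ be the Coxeter group generated by the affine reflections of $\bX$.

The $T$-fixed points of $\Gr$ are the points $t^\lambda$, $\lambda\in\bX$. Write $\mu\le\lambda$ if $t^\mu\in\overline{It^\lambda}$, and $\mu\preceq\lambda$ if $\lambda-\mu$ is a sum of positive coroots. These orders agree on dominant weights. If $\lambda$ is dominant, then $\mu\le\lambda$ implies $\mu\preceq\lambda$. Both orders are total on each $\alpha$-string; for $\le$, this holds because any two points of a string are exchanged by an affine reflection.

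\subsection{Cohomology rings}

For graded modules put $(M\la n\ra)_i=M_{n+i}$. The symbols $\uHom$, $\uExt$, $\uRHom$ denote direct sums over all grading shifts.

Let $h$ be one of the ring spectra $H\Z$ and $\MU[1/n]$, $n\ge1$. Put $S=h^*(BT)$, and let $x_\alpha\in S$ be the first Chern class of $\alpha$. Then $S$ is the graded ring of power series over $h^*(\mathrm{pt})$ in the $x_\alpha$ with $\alpha$ simple. Let $\fm$ be the kernel of the augmentation from $S$ to $\Z$ or $\Z[1/n]$. Elements of $1+\fm$ of degree $0$ are units. So Nakayama's lemma holds for finitely generated graded $S$-modules, and the projective ones are free.

Every root is conjugate to a simple root. Hence the $x_\alpha$, $\alpha>0$, are pairwise non-associate prime elements. The reflection $s_\alpha$ acts trivially on $S/(x_\alpha)$, and $x_{-\alpha}\equiv-x_\alpha \pmod{x_\alpha^2}$. Let $Q=S[1/x_\alpha:\alpha>0]$, let $K$ be the fraction field of $S$, and let $S_{(\alpha)}$ be the localization of $S$ at $(x_\alpha)$. The latter is a discrete valuation ring containing $\mathbb{Q}$, and
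\begin{equation}\label{eqn:hartogs}
S=Q\cap\bigcap_{\alpha>0}S_{(\alpha)}.
\end{equation}
Subscripts $Q$, $K$, $(\alpha)$ indicate extension of scalars.

\subsection{Parity complexes}\label{ss:parity}

We use $I$-equivariant sheaves of $h$-modules in the analytic topology, with equivariance in the sense of the Borel construction. See \cite{volpe} for the six operations. Convolution is denoted $\star$.

Let $\nabla_\lambda$ be the $*$-extension of the unshifted constant sheaf on $It^\lambda$. Define $\nabla_w$ on the affine flag variety in the same way. For a simple affine reflection $s$, let $\cE_s$ be the constant sheaf on the corresponding projective line. The Thom isomorphism gives a triangle
\begin{equation}\label{eqn:gysin}
\nabla_e[-2]\to\cE_s\to\nabla_s\to,
\end{equation}
and $\nabla_s\star\nabla_w\cong\nabla_{sw}$ when $sw>w$.

A \emph{Bott--Samelson complex} is an object $\cE_{s_1}\star\cdots\star\cE_{s_m}\star\nabla_\omega$, where $It^\omega$ is a point. It is the direct image of the constant sheaf on a Bott--Samelson variety. For each $\lambda$, a reduced expression gives such a complex $\cE_\lambda$ which is supported on $\overline{It^\lambda}$ and is constant of rank one on $It^\lambda$.

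Call a complex \emph{$!$-even} (resp.\ \emph{$*$-even}) if it is supported on finitely many orbits and its $!$-restriction (resp.\ $*$-restriction) to each orbit is a finite sum of even shifts of the constant sheaf. Since $S$ is even, both classes are closed under extensions.

\begin{lem}\label{lem:even}
\begin{enumerate}
\item A Bott--Samelson complex $\cE$ is $*$-even, and $\nabla_w\star\cE$ is $!$-even for all $w\in W_{\mathrm{aff}}$.
\item If $\cE$ is $*$-even and $\cF$ is $!$-even, then $\Hom^\bullet(\cE,\cF)$ is an even free $S$-module of finite rank. Its formation commutes with change of $h$. Its nonequivariant counterpart is $\Hom^\bullet(\cE,\cF)\otimes_Sh^*(\mathrm{pt})$.
\end{enumerate}
\end{lem}
\begin{proof}
The complex $\nabla_w\star\cE_s$ is the $*$-extension of the constant sheaf on the union of the cells $w$ and $ws$. So it is an extension of even shifts of $\nabla_w$ and $\nabla_{ws}$. We also have $\nabla_y\star\nabla_\omega\cong\nabla_{y\omega}$. Induction shows that $\nabla_w\star\cE$ is $!$-even, and the same argument with $!$-extensions shows that $\cE$ is $*$-even. Part (2) is clear on a single orbit. In general, the long exact sequences coming from the stratification split into short ones by parity.
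\end{proof}

Let $\Parity_I(\Gr,h)$ be the additive category of summands of sums of shifted Bott--Samelson complexes. It contains every complex $\cF$ that is both $*$-even and $!$-even. Indeed, by (2) the generators of the costalks of $\cF$ lift to maps $\cE_\lambda[2m]\to\cF$. The sum of these maps has $!$-even fiber, so it splits, again by (2). A \emph{spherical parity complex} is a $G(\mathbb{C}[[t]])$-equivariant complex of $\MU$-modules that lies in $\Parity_I(\Gr,\MU)$.

Now let $\bk$ be an evenly graded $\LL$-algebra. Take formal sums of symbols $\cE\{m\}$, with $\cE$ a Bott--Samelson complex for $\MU$. Define morphisms $\cE\{m\}\to\cE'\{m'\}$ to be the elements of degree $m'-m$ in
\[
\Hom^\bullet(\cE,\cE')\otimes_S\bk ,
\]
where $S\to\LL\to\bk$ kills the $x_\alpha$. Let $\Parity_{(I)}(\Gr,\bk)$ be the idempotent completion of this category, and put
\[
\DmixI(\Gr,\bk)=\Kb\Parity_{(I)}(\Gr,\bk).
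\]
By Lemma \ref{lem:even}(2), these morphisms are the nonequivariant cobordism groups tensored with $\bk$. In that form the definition applies to any reductive $G$. For the additive law over a field it gives the categories of \cite{jmw,arc}.

\subsection{Conical quotients}\label{ss:conical}

Let $\BB=\Tv\ltimes\UU$, where $\UU$ is a unipotent group over $\Z$ whose coordinate ring is polynomial on finitely many generators of weight $\succ0$. Thus $\UU$ lowers weights in every representation. Let $R$ be a graded ring, and let $A$ be a polynomial $R$-algebra on finitely many homogeneous generators of weight $\succ0$, with an action of $\BB$. We assume that all structures are compatible with the gradings, and we call $[\Spec A/\BB]$ a \emph{conical quotient}. Vector bundles on it are always graded. We will use the following standard facts.

\begin{enumerate}
\item[(C1)] A $\Tv$-equivariant map between two affine spaces of this kind is an isomorphism if its differential along the zero section is one. This is Nakayama's lemma for the weight grading.
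\item[(C2)] Every vector bundle is filtered by bundles $P_\lambda\otimes_R\cO(\lambda)$, with lower weights first. Here the $P_\lambda$ are the weight spaces of its restriction to the zero section. Indeed, as a $\Tv$-equivariant module it is $A\otimes_R\bigoplus P_\lambda$, and a summand of minimal weight is $\UU$-stable.
\item[(C3)] For vector bundles $X,X'$, the complex $\uRHom(X,X')$ is the weight zero part of the normalized cobar complex of $\UU$ with coefficients in $\Hom_A(X,X')$. This is a bounded complex of finitely generated projective $R$-modules, and it commutes with base change in $R$.
\item[(C4)] Every quasi-coherent sheaf is a quotient of a sum of vector bundles. So (C3) also computes $\uExt$ in the exact category of vector bundles. By Tannaka duality \cite{lurie}, an exact $R$-linear tensor equivalence between two such categories that commutes with shifts comes from a $\Gm$-equivariant isomorphism of stacks over $R$.
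\end{enumerate}

\section{Lattices}\label{sect:lattices}

\subsection{Lattices with flags}

\begin{defn}\label{defn:lattice}
A \emph{lattice} is a graded free $S$-module $M$ of finite rank, with a decomposition $M_Q=\bigoplus_{\lambda\in\bX}M^\lambda$ into graded $Q$-submodules, such that for each $\alpha>0$ the module $M_{(\alpha)}$ is stable under
\begin{enumerate}
\item[(i)] the projection onto $\bigoplus_{\lambda\in\Sigma}M^\lambda$, for each $\alpha$-string $\Sigma$;
\item[(ii)] the operator $D_\alpha$ that acts on $M^\lambda$ by $\la\alpha,\lambda\ra x_\alpha$.
\end{enumerate}
Morphisms are graded $S$-linear maps that respect the decompositions.
\end{defn}

The \emph{support} of $M$ is the set of $\lambda$ with $M^\lambda\ne0$. Let $S(\lambda)$ be the lattice $S$ with support $\lambda$. Tensor products and duals of lattices are lattices. Conditions (i) and (ii) pass to kernels and to torsion-free cokernels.

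Let $\unlhd$ be either $\le$ or $\preceq$, and refine it to a total order on the support of $M$. Let $M_{\unlhd\lambda}$ be the intersection of $M$ with the sum of the $M^\mu$ up to $\lambda$ in this total order, and let $M_{[\lambda]}$ be its image in $M^\lambda$. We say that $M$ has a \emph{$\unlhd$-flag} if every $M_{[\lambda]}$ is graded free of finite rank.

\begin{lem}\label{lem:order}
The existence of a $\unlhd$-flag, and the modules $M_{[\lambda]}$ when it exists, do not depend on the refinement.
\end{lem}
\begin{proof}
It suffices to exchange two adjacent incomparable weights $\lambda,\mu$. The subquotient $N$ with support $\{\lambda,\mu\}$ is free. These weights lie on no common string, so by (i) the projection onto $N^\lambda$ preserves every $N_{(\alpha)}$. By \eqref{eqn:hartogs} it preserves $N$, so $N$ splits.
\end{proof}

Let $\sB$ be the category of lattices with a $\le$-flag, and $\sP$ that of lattices with a $\preceq$-flag. In either one, call a sequence exact if it is exact on every $M_{[\lambda]}$. A morphism that is surjective on all $M_{[\lambda]}$ has a kernel with a flag. A morphism that is split injective on all $M_{[\lambda]}$ has a cokernel with a flag. Hence $\sB$ and $\sP$ are exact categories, and they are idempotent complete.

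A translation-invariant refinement of $\preceq$ shows that $\sP$ is closed under tensor product, and that this product is exact. \emph{On lattices with dominant support, the exact categories $\sB$ and $\sP$ coincide.}

\subsection{Reflection functors}\label{ss:reflection}

The group $W_{\mathrm{aff}}$ acts on $S$ through the finite Weyl group. For a lattice $M$, let ${}^wM$ be the group $M$ with $S$ acting through $w^{-1}$ and with $({}^wM)^{w\lambda}=M^\lambda$. It is a lattice. If $w$ is the translation by $\nu$, then ${}^wM=M\otimes S(\nu)$.

For a simple affine reflection $s$ with linear part $s_\alpha$, put
\[
\theta_sM=\{(m,m')\in M\oplus{}^sM : m-m'\in x_\alpha M\}.
\]
The map $m\mapsto(x_\alpha m,0)$ and the second projection give a short exact sequence of $S$-modules
\begin{equation}\label{eqn:ses}
0\to M\la-2\ra\to\theta_sM\to{}^sM\to0 .
\end{equation}
Exchanging the coordinates identifies $\theta_s({}^sM)$ with $\theta_sM$.

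\begin{lem}\label{lem:adjoint}
The module $\theta_sM$ is a lattice. There is a natural isomorphism $\Hom(\theta_sM,N\la-2\ra)\cong\Hom(M,\theta_sN)$. Under it, restriction to $M\la-2\ra$ corresponds to composition with the first projection $\theta_sN\to N$.
\end{lem}
\begin{proof}
At a root $\gamma\ne\pm\alpha$, the localization of $\theta_sM$ is that of $M\oplus{}^sM$. At $\alpha$, condition (i) holds because $s$ preserves each $\alpha$-string. The operator $D_\alpha$ of ${}^sM$ acts on $M^\lambda$ by $(c-\la\alpha,\lambda\ra)x_{-\alpha}$ for a constant $c\in\Z$. It is therefore congruent to the operator $D_\alpha$ of $M$ modulo $x_\alpha\mathrm{End}(M_{(\alpha)})$. This gives (ii).

A morphism $M\to\theta_sN$ is a pair $f:M\to N$, $g:M\to{}^sN$ with $f\equiv g$ modulo $x_\alpha N$. Regard $g$ as a morphism ${}^sM\to N$, and put $\phi(m,m')=(f(m)-g(m'))/x_\alpha$. The inverse construction is $f(m)=\phi(x_\alpha m,0)$ and $g(m')=-\phi(0,x_\alpha\cdot m')$.
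\end{proof}

A \emph{Bott--Samelson lattice} is a shift of $\theta_{s_1}\cdots\theta_{s_m}S(\omega)$, with $\omega$ minimal for $\le$.

\begin{lem}\label{lem:proj}
The functor $\theta_s$ preserves $\sB$ and is exact on it. Bott--Samelson lattices are projective in $\sB$.
\end{lem}
\begin{proof}
Refine $\le$ so that the orbits of $s$ are intervals. The functor $\theta_s$ commutes with the resulting filtration by $s$-stable sets. So we may consider a lattice $N$ supported on one orbit of $s$. If that orbit is a point, \eqref{eqn:ses} gives the claim.

Otherwise write the orbit as $\lambda<\mu$, and let $p,q$ be the projections onto $N^\lambda,N^\mu$. The operator $x_\alpha p$ preserves $N_{(\alpha)}$ by (ii), and the other $N_{(\gamma)}$ by (i). So it preserves $N$. It follows that
\begin{align*}
(\theta_sN)_{[\lambda]}&=\{(-x_\alpha p(n),\,x_\alpha q(n)):n\in N\},\\
(\theta_sN)_{[\mu]}&=\{(q(n),\,p(n)):n\in N\},
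\end{align*}
where the formulas use the untwisted action of $x_\alpha$. The first module is naturally an extension of ${}^sN_{[\mu]}\la-2\ra$ by $N_{[\lambda]}\la-2\ra$. The second is naturally an extension of $N_{[\mu]}$ by ${}^sN_{[\lambda]}$. Hence both are free, and both are exact in $N$.

For $\omega$ minimal, $\uHom(S(\omega),N)=N_{[\omega]}$ is exact in $N$. By Lemma \ref{lem:adjoint}, $\theta_s$ preserves projectives.
\end{proof}

Call $M\in\sB$ \emph{$s$-positive} if ${}^sM\in\sB$ and \eqref{eqn:ses} is exact in $\sB$.

\begin{lem}\label{lem:positive}
If $M,N$ are $s$-positive and $\uExt^{>0}_\sB(M,N)=0$, then $\uExt^{>0}_\sB({}^sM,{}^sN)=0$.
\end{lem}
\begin{proof}
Since $\theta_s$ is exact, the adjunction extends to $\uExt$-groups. Up to shift, it identifies the restriction map
\[
\uExt^i(\theta_sM,{}^sN)\to\uExt^i(M,{}^sN)
\]
with the map $\uExt^i(M,\theta_sN)\to\uExt^i(M,{}^sN)$ induced by \eqref{eqn:ses} for $N$. By hypothesis the latter is surjective for $i\ge0$ and injective for $i\ge1$. Now apply the long exact sequence of \eqref{eqn:ses} for $M$.
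\end{proof}

\section{Parity complexes and lattices}\label{sect:parity}

\subsection{Equivariant cohomology}

Put $\VV\cF=h^*_T(\Gr,\cF)$. Each $I$-orbit is a vector space whose $T$-weights are roots. So the localization theorem gives
\[
(\VV\cF)_Q=\bigoplus_\lambda h_T^*(\cF_{t^\lambda})\otimes_SQ,
\]
and $\VV\nabla_\lambda=S(\lambda)$. If $\cF$ is $!$-even, then $\VV\cF$ is free, and $(\VV\cF)_{[\lambda]}$ (for the order $\le$) is the cohomology of the $!$-restriction of $\cF$ to $It^\lambda$. By parity, a triangle of $!$-even complexes gives a short exact sequence on each of these modules.

\begin{lem}\label{lem:Vconv}
If $\cF$ is $!$-even and $M=\VV\cF$, then $\VV(\cE_s\star\cF)\cong\theta_sM$ and $\VV(\nabla_s\star\cF)\cong{}^sM$. The map between them induced by \eqref{eqn:gysin} is the second projection.
\end{lem}
\begin{proof}
The first group is $h_T^*(\mathbb{P}^1,\mathcal L)$, where $\mathcal L$ is a locally constant complex with fiber $R\Gamma(\Gr,\cF)$, equivariant for the minimal parahoric subgroup. The second is $h_T^*(\mathbb{P}^1\smallsetminus\{0\},\mathcal L)$.

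The two standard charts have cohomology $M$ and ${}^sM$, where the second identification uses a lift $\dot s$ of $s$. By the Gysin sequence, their intersection has cohomology $M/x_\alpha M$. This is the $\ker(\alpha)$-equivariant cohomology of a fiber. The element $\dot s$ lies in a connected rank-one subgroup that centralizes $\ker(\alpha)$. Hence both restriction maps are reduction modulo $x_\alpha$, and the Mayer--Vietoris sequence gives $\theta_sM$. The fixed points over $\infty$ are the $\dot s$-translates of those over $0$, so the decompositions match.
\end{proof}

Thus $\VV$ takes Bott--Samelson complexes to Bott--Samelson lattices.

\begin{prop}\label{prop:ff}
The functor $\VV$ is fully faithful on $\Parity_I(\Gr,h)$.
\end{prop}
\begin{proof}
Let $\cE$ be the direct image of the constant sheaf under a Bott--Samelson map $p:Z\to\Gr$. We first show that $\VV\cE\to h_T^*(\cE_{t^\lambda})$ is surjective.

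The product of $T$ with loop rotation acts on $Z$ with finitely many fixed points. Choose a generic cocharacter of this torus that contracts an open neighborhood $O$ of $t^\lambda$ in $p(Z)$ to $t^\lambda$. (A conjugate of loop rotation contracts the translated big cell, and one perturbs it.) Then $p^{-1}(O)$ and its complement are unions of Bia{\l}ynicki-Birula cells of the smooth projective variety $Z$ \cite{bb}. The cohomology of $Z$ with supports in the complement is therefore even. By contraction, $h_T^*(p^{-1}(O))=h_T^*(\cE_{t^\lambda})$, which is even as well. Surjectivity follows.

Consequently $\Hom^\bullet(\cE,\nabla_\lambda)$ and $\uHom(\VV\cE,S(\lambda))$ are both the $S$-dual of $h^*_T(\cE_{t^\lambda})$. Any $!$-even complex $\cF$ is an iterated extension of even shifts of the $\nabla_\lambda$. On such extensions $\Hom^\bullet(\cE,-)$ is exact and $\uHom(\VV\cE,\VV(-))$ is left exact. So the two functors agree on $\cF$.
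\end{proof}

\subsection{Translations}

Let $\nu$ be the sum of the positive coroots, and write $M[\![a]\!]=M\otimes S(a\nu)$ for $a\in\Z$. This is an exact autoequivalence of $\sP$.

\begin{lem}\label{lem:translate}
Let $E,E'$ be Bott--Samelson lattices. Then $E\in\sP$, and $E[\![a]\!]\in\sB$ for $a\ge0$. For $0\le a\le b$ we have
\[
\uExt^{>0}_\sB(E[\![a]\!],E'[\![b]\!])=0 .
\]
\end{lem}
\begin{proof}
Up to shift, $E=\VV\cE$. By Lemmas \ref{lem:even} and \ref{lem:Vconv}, ${}^wE=\VV(\nabla_w\star\cE)$ lies in $\sB$ for all $w$. If $sw>w$, convolving \eqref{eqn:gysin} with $\nabla_w\star\cE$ gives a triangle of $!$-even complexes. So ${}^wE$ is $s$-positive.

For large $a$ the lattice $E[\![a]\!]\in\sB$ has dominant support, so $E\in\sP$. By Lemma \ref{lem:proj} we have $\uExt_\sB^{>0}(E,E'[\![b-a]\!])=0$. Lengths of dominant translations add. We may therefore apply Lemma \ref{lem:positive} repeatedly along a reduced expression for the translation by $a\nu$.
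\end{proof}

\begin{lem}\label{lem:cover}
Every $M\in\sP$ admits an admissible epimorphism in $\sP$ from a finite sum of lattices $E[\![-a]\!]$, with $E$ Bott--Samelson and $a\ge0$.
\end{lem}
\begin{proof}
After translating, we may assume that $M$ has dominant support. Let $\lambda$ be in the support, and put $E_\lambda=\VV\cE_\lambda$. Then $\lambda$ is the largest element of the support of $E_\lambda$ for both orders, and $(E_\lambda)_{[\lambda]}$ has rank one. So each basis vector of $M_{[\lambda]}$ defines a map from a shift of $E_\lambda$ to the top quotient $M_{[\lambda]}$ of $M_{\unlhd\lambda}$. By Lemma \ref{lem:proj} it lifts to $M_{\unlhd\lambda}\subset M$. The sum of all these maps is surjective on every $M_{[\lambda]}$.
\end{proof}

\begin{thm}\label{thm:constructible}
The functor $\VV$ induces an equivalence
\[
\Kb\Parity_I(\Gr,h)\simto\Db(\sP).
\]
\end{thm}
\begin{proof}
Let $E,E'$ be Bott--Samelson lattices and let $\xi\in\mathrm{Ext}^i_\sP(E,E')$, with $i>0$. By Lemma \ref{lem:cover}, there is an exact sequence
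\[
0\to N\to P_{i-1}\to\cdots\to P_0\to E\to0
\]
in $\sP$ such that $\xi$ is represented by a map $f:N\to E'$, and each $P_j$ is a sum of lattices $E''[\![-a]\!]$ as in that lemma.

Apply $[\![b]\!]$, with $b$ so large that it exceeds all these $a$ and all lattices involved acquire dominant support. The sequence becomes exact in $\sB$. By Lemma \ref{lem:translate}, $E[\![b]\!]$ and the $P_j[\![b]\!]$ have no higher extensions to $E'[\![b]\!]$ in $\sB$. By dimension shifting, $f[\![b]\!]$ extends to $P_{i-1}[\![b]\!]$. Then $f$ extends to $P_{i-1}$, so $\xi=0$. Together with Proposition \ref{prop:ff}, this proves full faithfulness.

In the $\preceq$-flag of $E_\lambda$, a shift of $S(\lambda)$ occurs once, and all other terms are shifts of $S(\mu)$ with $\mu<\lambda$. By induction every $S(\lambda)$ is in the essential image. These objects and their shifts generate $\Db(\sP)$.
\end{proof}

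\section{Vector bundles and lattices}\label{sect:bundles}

\subsection{Models}

Let $f_\alpha$ generate the weight space of $\Lie\Uv$ of weight $-\alpha^\vee$.

\begin{defn}
A \emph{model} is a conical quotient $[Y/\Bv]$ over $S$ such that $Y=\Spec A$ with $A=S[y_\alpha:\alpha>0]$, each $y_\alpha$ has degree $2$ and weight $\alpha^\vee$, and the following conditions hold.
\begin{enumerate}
\item[(M1)] For all $\alpha>0$, $f_\alpha(y_\alpha)$ is a unit multiple of $x_\alpha$.
\item[(M2)] For $\alpha$ simple and $\kappa$ a residue field of $S/\fm$, the action of $\Bv$ on the hyperplane $y_\alpha=0$ in $Y_\kappa$ extends to the minimal parabolic subgroup $P^\vee_\alpha$.
\end{enumerate}
\end{defn}

The hyperplane in (M2) is $\Bv$-stable because, by (M1), $y_\alpha$ is $\Uv$-invariant on $Y_\kappa$. For $h=H\Z$, a model is given by
\begin{equation}\label{eqn:additive}
Y=(\mathfrak g^\vee/\mathfrak u^\vee)^*,\qquad A=\Sym(\mathfrak g^\vee/\mathfrak u^\vee),\qquad S=\Sym(\mathfrak t^\vee),
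\end{equation}
where Gothic letters denote Lie algebras. Here (M1) is the $\mathfrak{sl}_2$ relation, and the hyperplane in (M2) is $(\mathfrak g^\vee/\mathfrak p_\alpha^\vee)^*$.

Fix a model. Let $\sigma\in Y(S)$ be the \emph{Kostant section}, on which $y_\alpha=1$ for $\alpha$ simple and $y_\alpha=0$ otherwise. We regrade all modules by subtracting $\la2\rho,\lambda\ra$ from the degree of a vector of weight $\lambda$, where $2\rho$ is the sum of the positive roots of $G$. This makes $\sigma$ homogeneous. We identify a vector bundle $X$ with its module of sections $\bigoplus_\mu X_\mu$.

\begin{lem}\label{lem:dense}
Let $X$ be a vector bundle and $N$ any $S$-module. A $\Uv$-invariant element of $X_\mu\otimes_SN$ that vanishes along $\sigma$ is zero.
\end{lem}
\begin{proof}
By (C2) we may take $X=A$. Consider the map of finite free $S$-modules
\[
A_\mu\to(A\otimes\Z[\Uv])_\mu\oplus S,\qquad f\mapsto(\mathrm{coaction}(f)-f\otimes1,\ f(\sigma)).
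\]
We claim that it is split injective. By Nakayama's lemma, it suffices to prove injectivity over each residue field $\kappa$ of $S/\fm$.

Let $f\neq0$ be a $\Uv$-invariant weight vector in $A\otimes\kappa$. We must show that $f(\sigma)\ne0$. After dividing by simple coordinates $y_\alpha$, we may assume that none of them divides $f$. Let $\mu\succeq0$ be its weight. For each simple $\alpha$, the restriction of $f$ to the hyperplane $y_\alpha=0$ spans a $\Bv$-stable line in a $P_\alpha^\vee$-module. So $\la\alpha,\mu\ra\le0$ for all simple $\alpha$. This forces $\mu=0$, and $f$ is a nonzero constant.
\end{proof}

\subsection{Restriction to the Kostant section}

By (M1) and (C1), the orbit map $\Uv\to Y$ of the zero section is an isomorphism over $Q$. So for each vector bundle $X$ there is a canonical identification
\[
X_Q=A\otimes_S\bigoplus_\lambda M^\lambda ,
\]
where $M^\lambda$ is the space of $\Uv$-invariants of weight $\lambda$ in $X_Q$. Evaluation at $\sigma$ on the factor $A$ identifies $\sigma^*X$ with a free $S$-submodule $\ev(X)\subset\bigoplus M^\lambda$.

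\begin{thm}\label{thm:coherent}
The functor $\ev$ is an equivalence of exact tensor categories
\[
\Vect^{\Gm}([Y/\Bv])\simto\sP .
\]
\end{thm}
\begin{proof}
\emph{Step 1. Reduction to rank one.} Fix $\alpha>0$. Let $Y_\alpha=\Spec S[y_\alpha]$ be the fixed locus of $\ker(\alpha^\vee)\subset\Tv$ in $Y$. Let $B_\alpha$ be generated by $\Tv$ and the root subgroup of $f_\alpha$. By (M1) and (C1), the map $\Bv\times^{B_\alpha}Y_\alpha\to Y$ is an isomorphism over $S_{(\alpha)}$.

So $\sigma$ is conjugate under $\Uv(S_{(\alpha)})$ to a point $y_\alpha=c$ of $Y_\alpha$, and evaluation at that point gives the same module $\ev(X)_{(\alpha)}$. Modulo $x_\alpha$, the function $y_\alpha$ on $Y_\alpha$ extends to a nonzero $\Uv$-invariant function of weight $\alpha^\vee$ on $Y$. By Lemma \ref{lem:dense}, $c$ is a unit of $S_{(\alpha)}$. Put $y=y_\alpha/c$.

\emph{Step 2. The rank one case.} Fix an $\bX$-graded $K$-vector space $M_K=\bigoplus M^\lambda_K$. Consider the $\bX$-graded finite free $S_{(\alpha)}[y]$-submodules $X$ of full rank in $K[y]\otimes M_K$. Setting $y=1$ embeds each $X_\mu$ in $M_K$, and gives a lattice $M\subset M_K$ over $S_{(\alpha)}$ satisfying (i). Since $X/yX$ is torsion-free, the image of $X_\mu$ is
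\begin{equation}\label{eqn:rees}
M\cap\bigoplus_{j\ge0}M_K^{\mu-j\alpha^\vee}.
\end{equation}
Conversely, for any $M$ satisfying (i), this formula defines a graded free module $X$.

On $y^jM_K^{\lambda}$ with $\lambda=\mu-j\alpha^\vee$, the operator $f_\alpha$ is $jf_\alpha(y)y^{-1}$, and $2j=\la\alpha,\mu-\lambda\ra$. So on \eqref{eqn:rees} it becomes a unit multiple of $\la\alpha,\mu\ra x_\alpha-D_\alpha$. Since $S_{(\alpha)}$ contains $\mathbb{Q}$, the module $X$ is $B_\alpha$-stable if and only if $M$ satisfies (ii).

Hence, over $S_{(\alpha)}$, $\ev$ is an equivalence between vector bundles and modules satisfying (i) and (ii) for $\alpha$.

\emph{Step 3. Full faithfulness.} By Step 2, $\ev(X)$ is a lattice. By (C2) it has a $\preceq$-flag, whose terms are the weight spaces of $X$ along the zero section. So $\ev$ is a tensor functor to $\sP$ that preserves and reflects exactness. By \eqref{eqn:hartogs}, a morphism over $Q$ preserves two given bundles, or two given lattices, if and only if it does so over each $S_{(\alpha)}$. Step 2 now gives full faithfulness.

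\emph{Step 4. Essential surjectivity.} Let $M\in\sP$, let $\mu$ be maximal in its support, and let $M'$ be the kernel of $M\to M_{[\mu]}$. By induction, $M'=\ev(X')$. Choose a homogeneous basis $(e_j)$ of $M_{[\mu]}$ and homogeneous lifts $e_j+m_j\in M$, with $m_j\in M'_Q$.

By Step 2, $M_{(\alpha)}$ comes from a bundle over $S_{(\alpha)}$. That bundle is spanned by $X'_{(\alpha)}$ and elements $e_j+c_{j,\alpha}$ with $c_{j,\alpha}\in X'_\mu\otimes K$. The class of $c_{j,\alpha}$ in $X'_\mu\otimes K/S_{(\alpha)}$ is $\Uv$-invariant, and $\ev(c_{j,\alpha})\equiv m_j$ modulo $M'_{(\alpha)}$.

By \eqref{eqn:hartogs} there is an exact sequence
\[
0\to Q/S\to\bigoplus_{\alpha>0}K/S_{(\alpha)}\to N\to0 .
\]
The image of $(c_{j,\alpha})_\alpha$ in $X'_\mu\otimes N$ is invariant. It vanishes along $\sigma$, because $m_j$ lies in $M'_Q$. By Lemma \ref{lem:dense} it is zero. So there is $c_j\in X'_\mu\otimes Q$ that is invariant modulo $X'_\mu$ and satisfies $\ev(c_j)\equiv m_j$ modulo $M'$. Passing to a homogeneous component, we may assume that $c_j$ has the degree of $e_j$. Then $X=X'\oplus\bigoplus_jA(e_j+c_j)$ is $\Bv$-stable and $\ev(X)=M$.
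\end{proof}

\section{The Springer resolution of a formal group law}\label{sect:fgl}

\subsection{Construction of a model}\label{ss:UF}

Let $F$ be a formal group law over $\bk$, and let $C$ be the Cartier dual of its formal group. This is a flat affine group scheme. Its representations are modules with a locally nilpotent operator $z$, and their tensor product is given by $F$. For an affine group $H$, let $H_F$ be the functor of homomorphisms $C\to H$. By the Tannakian formalism, its points are the families \eqref{eqn:Fder}. Giving $z$ degree $2$ defines an action of $\Gm$.

Let $B^\vee_{\mathrm{ad}}\supset T^\vee_{\mathrm{ad}}$ be the images of $\Bv\supset\Tv$ in the adjoint group. By Cartier duality, $(T_{\mathrm{ad}}^\vee)_F$ is a power of the formal group. Each coroot $\alpha^\vee$ defines a function $x_{\alpha^\vee}$ on it, and the simple coroots give coordinates.

\begin{lem}\label{lem:BF}
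The map $(B^\vee_{\mathrm{ad}})_F\to(T^\vee_{\mathrm{ad}})_F$ is a trivial affine space bundle, with fiber $U_F^\vee$ over the origin. It has coordinates $y_\alpha$, $\alpha>0$, of degree $2$ and weight $\alpha^\vee$, such that $f_\alpha(y_\alpha)$ is a unit multiple of $x_{\alpha^\vee}$.
\end{lem}
\begin{proof}
The regular representation $\cO(C)$ is the dual of $\bk[[z]]$. So there is a resolution $0\to\bk\to\cO(C)\xrightarrow{z}\cO(C)\to0$ that splits over $\bk$. It follows that the Hochschild cohomology of $C$ vanishes in degrees $\ge2$, for all representations and after any base change.

Let $\chi$ be a character of $C$, with $z$ acting by a nilpotent scalar $a$. The $1$-cocycles with values in $\chi$ correspond to the nilpotent matrices $\left(\begin{smallmatrix}a&y\\0&0\end{smallmatrix}\right)$, with $y$ arbitrary. Conjugation by $\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$ replaces $y$ by $y-au$.

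Now filter $\Uv$ by $\Bv$-stable subgroups whose successive quotients are the root groups. At each stage the obstruction to lifting a homomorphism from $C$ lies in $H^2$, so it vanishes. The lifts form a torsor under the $1$-cocycles, hence under $\mathbb{G}_{\mathrm a}$. These torsors have affine bases over each infinitesimal neighborhood of the origin. They can therefore be trivialized compatibly, and equivariantly for $\Tv\times\Gm$. The last assertion is the matrix computation above, with $a=x_{-\alpha^\vee}$.
\end{proof}

\begin{prop}\label{prop:BF}
Let $h=\MU[1/n]$, and suppose that $\ell$ is invertible in $\Z[1/n]$. Then there is a model whose fiber over $\Spec\LL[1/n]$ is $[U_F^\vee/\Bv]$, where $F$ is the universal law.
\end{prop}
\begin{proof}
Normalize the invariant form so that short coroots have square length $2$. It defines a linear map from the coroot lattice to the root lattice, sending $\alpha^\vee$ to $d_\alpha\alpha$ with $d_\alpha\mid\ell$. The induced map $x_{\alpha^\vee}\mapsto[d_\alpha]_F(x_\alpha)$ identifies the graded ring of functions on $(T^\vee_{\mathrm{ad}})_F$ with $S$. It takes $x_{\alpha^\vee}$ to a unit multiple of $x_\alpha$.

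Let $A$ be the direct sum of the homogeneous weight spaces in the ring of functions on $(B_{\mathrm{ad}}^\vee)_F$. By Lemma \ref{lem:BF}, $A=S[y_\alpha]$. The conjugation action of $\Bv$ preserves $A$, because $\Uv$ lowers weights and each weight space has finite rank. Condition (M1) holds by the lemma. The hyperplane in (M2) is $H_F$, where $H$ is the unipotent radical of $P_\alpha^\vee$, and $P_\alpha^\vee$ acts on it by conjugation.
\end{proof}

\subsection{An obstruction at the lacing number}

\begin{prop}\label{prop:sharp}
If $h=\MU[1/n]$ and $\ell$ is not invertible in $\Z[1/n]$, then there is no model.
\end{prop}
\begin{proof}
Let $p\nmid n$ be the multiplicity of an edge joining a long simple root $a$ to a short simple root $b$. Put $\alpha_1=a$, $\alpha_2=(p-1)a+pb$ and $\alpha_3=a+b$. Then $\alpha_1^\vee+\alpha_2^\vee=\alpha_3^\vee$ and $[f_{\alpha_1},f_{\alpha_2}]=\pm pf_{\alpha_3}$.

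In a model, $f_\alpha$ kills the decomposable monomials of weight $\alpha^\vee$, so it maps $A_{\alpha^\vee}$ into $(x_\alpha)$. Applying the commutator to $y_{\alpha_3}$ gives $px_{\alpha_3}\in(x_{\alpha_1},x_{\alpha_2})$. Set all simple coordinates other than $x=x_b$ equal to zero. We obtain $px=g(x)\,[p]_F(x)$, and necessarily $g(0)=1$. So $[p]_F(x)\equiv0$ modulo $p$. This is false for the multiplicative law, hence for the universal one.
\end{proof}

\section{The stack in general}\label{sect:general}

\subsection{Change of cohomology theory}\label{ss:change}

In this section $h=\MU$, and a bar indicates the corresponding object for $H\Z$. The surjection $S\to\bar S$ has kernel contained in $\fm$.

Conditions (i) and (ii) for $\alpha$ can be tested over $Q\cap S_{(\alpha)}$, which is obtained from $S$ by inverting the other $x_\gamma$. So extension of scalars defines an exact tensor functor $\sP\to\bar\sP$, and it commutes with the $\theta_s$. By Theorem \ref{thm:constructible} and Lemma \ref{lem:even}, the complex $\uRHom_\sP(M,N)$ is perfect over $S$, and
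\begin{equation}\label{eqn:bc}
\uRHom_\sP(M,N)\otimes^L_S\bar S\cong\uRHom_{\bar\sP}(\bar M,\bar N).
\end{equation}
The same holds for the passage from $\MU$ to $\MU[1/\ell]$.

By Theorem \ref{thm:coherent}, $\bar\sP$ is the category of vector bundles on the model \eqref{eqn:additive}. Hence \eqref{eqn:bc}, (C3) and Nakayama's lemma give
\begin{equation}\label{eqn:vanish}
\uRHom_\sP(S(\lambda),S(\mu))=0\quad\text{unless }\mu\preceq\lambda .
\end{equation}

\subsection{The construction}

Take a faithful representation of $\Bv$ over $\Z$, and form the associated bundle on \eqref{eqn:additive}. By Lemma \ref{lem:cover}, it is a quotient of $\bar E$ for some $E\in\sP$. Fix such an $E$. Then $\Lie\Uv$ acts faithfully on the fiber of $\bar E$ at the origin, modulo every prime.

Write $\bigoplus E_{[\lambda]}=S\otimes E_\Z$, where $E_\Z$ is a free abelian group graded by weight and degree. Let $\UU\subset\mathrm{GL}(E_\Z)$ consist of the operators $1+\xi$ such that $\xi$ strictly lowers weights for $\preceq$. Put $\BB=\Tv\ltimes\UU$. By Lemma \ref{lem:order}, a basis of $E_{[\lambda]}$ lifts to elements of $E$ supported in weights $\preceq\lambda$. So there is a homogeneous $u\in\UU(Q)$ with $E=u(S\otimes E_\Z)$.

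For a graded representation $V$ of $\BB$, free of finite rank over $\Z$, put
\[
\Phi(V)=u(S\otimes V)\subset Q\otimes V .
\]
Every such $V$ is a subquotient, by saturated submodules, of a sum of tensor products of $E_\Z$, its dual, and characters. So $\Phi(V)$ is a lattice. It has a $\preceq$-flag with terms $S\otimes V_\lambda$. Thus $\Phi$ is an exact tensor functor to $\sP$.

Let $O=\Z[\UU]$, with $\UU$ acting by left translation and $\Tv$ by conjugation. It is a union of finite rank representations, so $\Phi(O)\subset Q[\UU]$ is an algebra and a union of lattices. For $M\in\sP$ put
\[
\Psi(M)=\bigoplus_{\lambda\in\bX}\uHom\bigl(S(\lambda),M\otimes\Phi(O)\bigr),\qquad A=\Psi(S(0)).
\]
By \eqref{eqn:vanish}, each summand and its derived functors depend only on a finite rank part of $O$. Concretely, $A$ is the span of the weight vectors of $Q[\UU]$ that lie in $u\cdot S[\UU]$. Right translation makes $A$ a $\BB$-algebra and $\Psi(M)$ a $\BB$-equivariant $A$-module.

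\begin{lem}\label{lem:acyclic}
We have $\uExt_\sP^{>0}(S(\lambda),\Phi(O))=0$ for all $\lambda$. The ring $A$ is polynomial over $S$ on finitely many homogeneous generators of weight $\succ0$.
\end{lem}
\begin{proof}
We first work over $\bar S$. Taking the fiber at the origin of \eqref{eqn:additive} turns $\bar\Phi$ into a tensor functor from representations of $\BB$ to representations of $\Bv$. It preserves the underlying weight-graded modules, so it is restriction along a homomorphism $\Bv\to\BB$.

By the choice of $E$, the map $\Lie\Uv\to\Lie\UU$ is split injective. Choose a homogeneous $\Tv$-stable complement $\mathfrak z$, and put $Z=1+\mathfrak z\subset\UU$. By (C1), multiplication $\Uv\times Z\to\UU$ is an isomorphism.

The complex $\bigoplus_\lambda\uRHom(\bar S(\lambda),\bar\Phi(O))$ computes the $\Uv$-cohomology of the module of sections of $\bar\Phi(O)$. Filter that module by powers of the ideal of the origin. The filtration is finite in each weight and degree, and the associated graded algebra is
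\[
\Sym(\mathfrak g^\vee/\mathfrak u^\vee)\otimes\Z[\Uv\times Z].
\]
This has no higher $\Uv$-cohomology, and its ring of invariants is the polynomial ring $\Sym(\mathfrak g^\vee/\mathfrak u^\vee)\otimes\Z[Z]$. So the lemma holds over $\bar S$.

By \eqref{eqn:bc} and Nakayama's lemma, $\uRHom_\sP(S(\lambda),\Phi(O))$ is a finite free module $A_\lambda$ in degree $0$, with $A_\lambda\otimes_S\bar S=\bar A_\lambda$. Lift the polynomial generators of $\bar A$ to $A$. The resulting map from a polynomial ring to $A$ is bijective on each weight space, again by Nakayama's lemma.
\end{proof}

Thus $\fX=[\Spec A/\BB]$ is a conical quotient over $S$.

\begin{thm}\label{thm:general}
The functor $\Psi$ is an equivalence of exact tensor categories $\sP\simto\Vect^\Gm(\fX)$. The base change of $\fX$ to $H\Z$ is the model \eqref{eqn:additive}. Its base change to $\MU[1/\ell]$ is the model of Proposition \ref{prop:BF}.
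\end{thm}
\begin{proof}
By Lemma \ref{lem:acyclic} and induction on a flag, $M\otimes\Phi(O)$ has no higher extensions from any $S(\lambda)$. So $\Psi$ is exact. It sends $S(\lambda)$ to the line bundle $\cO(\lambda)$, and hence takes values in vector bundles. The natural map $\Psi(M)\otimes_A\Psi(N)\to\Psi(M\otimes N)$ is an isomorphism for rank one lattices, hence in general.

Consider the map
\[
\uRHom_\sP(S(0),M)\to R\Gamma(\BB,\Psi(M)).
\]
Suppose that $M$ is replaced by $M\otimes\Phi(O)$. Then $\Psi(M)$ is replaced by $\Psi(M)\otimes O$, and both sides reduce to the weight zero part of $\Psi(M)$. Now apply $M\otimes\Phi(-)$ to the normalized cobar resolution of the trivial $\BB$-module. Its terms are sums of twists of $M\otimes\Phi(O)$, and by \eqref{eqn:vanish} only finitely many contribute. So the map is an isomorphism for every $M$.

By twisting and d\'evissage, $\Psi$ induces isomorphisms on all $\uExt$-groups. It is essentially surjective by (C2).

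By Lemma \ref{lem:acyclic} and \S\ref{ss:change}, the construction of $A$ commutes with the two base changes, and the argument above applies after either one. The last assertions therefore follow from Theorem \ref{thm:coherent} and (C4).
\end{proof}

By (C4), $\fX$ does not depend on the choices of $E$ and $u$. Combining Theorems \ref{thm:constructible} and \ref{thm:general} gives the $I$-equivariant form of the main result:
\begin{equation}\label{eqn:equivariant}
\Kb\Parity_I(\Gr,\MU)\simto\Db\Vect^\Gm(\fX).
\end{equation}

\section{The main result}\label{sect:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $G$ is adjoint, and put
\[
\fN=[\Spec(A\otimes_S\LL)/\BB].
\]
This is a quotient of an affine space by a smooth group, so it is smooth over $\LL$. Parts (1) and (2) follow from Theorem \ref{thm:general}.

For Bott--Samelson complexes $\cE,\cE'$, \eqref{eqn:equivariant} identifies $\uRHom(\Psi\VV\cE,\Psi\VV\cE')$ with the free module $\Hom^\bullet(\cE,\cE')$, placed in degree $0$. By (C3), the same complex computed on $\fN_\bk$ is $\Hom^\bullet(\cE,\cE')\otimes_S\bk$. So $\Psi\VV$ induces a fully faithful functor from $\Parity_{(I)}(\Gr,\bk)$ to vector bundles on $\fN_\bk$, and there are no higher extensions between objects in its image. It extends to a fully faithful triangulated functor $P$ with $P(\cF\{1\})\cong P(\cF)\la1\ra$.

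The essential image of $P$ contains all shifts of the $\cO(\lambda)$, by \eqref{eqn:equivariant}. It is closed under summands, because the bounded homotopy category of an idempotent complete category is idempotent complete \cite{bs}. By (C2), $P$ is an equivalence.

For (3), let $\cE$ be a spherical parity complex and $\cF$ a Bott--Samelson complex. Then $\cF\star\cE$ is obtained by translating $\cE$ by an element that normalizes $I$ and then convolving with various $\cE_s$. So it is a parity complex.

Let $G_c\subset G$ be a maximal compact subgroup. The group of based polynomial loops in $G_c$ maps homeomorphically and $G_c$-equivariantly onto $\Gr$ \cite[\S8.6]{ps}. This identifies the convolution space with $\Gr\times\Gr$, the twisted product of $\cF$ and $\cE$ with $\cF\boxtimes\cE$, and the convolution map with multiplication. Multiplication sends $(t^\lambda,t^\mu)$ to $t^{\lambda+\mu}$. The K\"unneth formula therefore gives an isomorphism of lattices
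\[
\VV(\cF\star\cE)\cong\VV\cF\otimes\VV\cE,
\]
natural in both variables. Since $\Psi$ is a tensor functor, (3) follows by extension of scalars and passage to complexes.

Finally, let $G$ be arbitrary, and form $A$ and $\UU$ for its adjoint group $G_{\mathrm{ad}}$. Their weights lie in the coroot lattice. So the dual torus $\Tv$ of $G$ acts on both, and we put $\fN=[\Spec(A\otimes_S\LL)/(\Tv\ltimes\UU)]$.

Both categories in the theorem are direct sums indexed by the quotient of $\bX$ by the coroot lattice: one by connected component, the other by central character. Each summand is canonically a summand of the corresponding category for $G_{\mathrm{ad}}$. These identifications respect tensor products and convolution with spherical parity complexes, which we take to be equivariant for $G_{\mathrm{ad}}(\mathbb{C}[[t]])$. So the equivalence and (3) follow from the adjoint case. The tensor equivalences behind (1) and (2) respect the line bundles $\cO(\lambda)$. They therefore assemble in the same way, and (C4) gives (1) and (2) for $G$.
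\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:good}]
The primes dividing $\ell$ are bad, so $\fN_\bk=[U_F^\vee/\Bv]$. Choose a split group $H$ with the same adjoint group as $\Gv$, and a representation $V$ of $H$ whose trace form on $\Lie H$ is perfect once the bad primes are inverted \cite[I.5.3]{ss}. Factor by factor, one can take the natural representation of a general linear, orthogonal or symplectic group, or the adjoint representation of an exceptional group.

Send a point $x$ of $U_F^\vee$ to the linear form $\xi\mapsto\mathrm{tr}(x_V\xi)$ on $\Lie H$. Since $x_V$ strictly lowers weights, this form vanishes on the Borel subalgebra. We obtain a $\Bv\times\Gm$-equivariant map $U_F^\vee\to(\mathfrak g^\vee/\mathfrak b^\vee)^*$. Its differential at the origin is the isomorphism $\mathfrak u^\vee\to(\mathfrak g^\vee/\mathfrak b^\vee)^*$ given by the trace form. By (C1) the map is an isomorphism.
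\end{proof}

\begin{rmk}\label{rmk:satake}
Consider the setting of \eqref{eqn:ar}. By the proof of Theorem \ref{thm:constructible}, $P$ takes the subcategory generated by the $\cE_\mu$ with $\mu\le\lambda$ to the one generated by the $\cO(\mu)$ with $\mu\le\lambda$. It takes $\cE_\lambda$ to a grading shift of $\cO(\lambda)$ modulo lower terms. As in \cite[\S8]{ar}, uniqueness of mutations then shows that $P$ takes parity sheaves to exotic tilting sheaves. By \cite[\S4]{mr1}, the indecomposable spherical parity sheaf labeled by a dominant weight $\lambda$ goes to $\mathrm T(\lambda)\otimes\cO_{\tcN}$, where $\mathrm T(\lambda)$ is the tilting $\Gv$-module. This is the sense in which Theorem \ref{thm:main}(3) extends the compatibility with the geometric Satake equivalence in \cite{ar}.
\end{rmk}

\end{document}
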